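\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ro}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\br}{\bar{\rho}}
\newcommand{\gln}{\mathrm{GL}_n}
\newcommand{\sln}{\mathrm{SL}_n}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Ddr}{D_{\mathrm{dR}}}
\newcommand{\Ddif}{D^+_{\mathrm{dif}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
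\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{The infinite fern without classical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be any number field and $p$ an odd prime which splits completely in $F$. We show that if an irreducible family of $n$-dimensional $p$-adic Galois representations of $F$ has one $\Q_p$-rational trianguline point in general position, then its trianguline points are Zariski dense. No self-duality is assumed, and the family need not contain a geometric point. We deduce that, for large $p$, an odd mod $p$ representation with large image which is generic at $p$ has, after adding finitely many ramified primes, a deformation space of the expected dimension in which the trianguline lifts are Zariski dense.
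\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with $r_1$ real and $r_2$ complex places. We write $\Gamma_F$ for its absolute Galois group and $\Gamma_{F,\cS}$ for the largest quotient unramified outside a finite set $\cS$, which will always contain the places above $p$ and $\infty$. An $n$-dimensional representation of $\Gamma_F$ is \emph{$\gln$-odd} if, for each complex conjugation, the multiplicities of the eigenvalues $1$ and $-1$ differ by at most one. Fakhruddin, Khare and Patrikis \cite{FKP} proved that, for large $p$, a $\gln$-odd mod $p$ representation which is absolutely irreducible over $F(\zeta_p)$ has a finitely ramified lift that is trianguline above $p$. With the determinant fixed, their lift moves in a trianguline family of dimension $r$, while the deformation space with no condition at $p$ is expected to have dimension $d$, where
\begin{equation}\label{e:dims}
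r=r_1\lfloor n/2\rfloor+r_2(n-1),\qquad d=r_1\lfloor n^2/2\rfloor+r_2(n^2-1).
\end{equation}
The codimension is $d-r=[F:\Q]\,n(n-1)/2$. We show here that one such family generates infinitely many others, and that together they are Zariski dense.

For $n=2$ and $F=\Q$ this is the infinite fern of Gouv\^ea and Mazur \cite{GM}, extended by B\"ockle \cite{Bo}. It was generalised to Hilbert modular forms and to polarized representations by Chenevier \cite{Ch1}, Allen \cite{Al}, Hellmann--Margerin--Schraen \cite{HMS} and Hernandez--Schraen \cite{HS}. For the local analogue see \cite{Col,Kis2,Ch2,BIP}. All these ferns branch at crystalline points, which are dense in each trianguline family because the family fills an open subset of weight space. Without a polarization, and unless $n=2$ and $F$ is totally real, $r$ is smaller than the dimension $[F:\Q](n-1)$ of weight space. Classical points are then expected to be sparse \cite{CM,APS,Ser}, and a given deformation space is not known to contain any. To our knowledge no density theorem was available in this situation.

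Let us say that a representation $\Gamma_{\Q_p}\to\gln(\Q_p)$ is \emph{generic trianguline} if its $(\varphi,\Gamma)$-module has a triangulation, defined over $\Q_p$, whose parameter $(\delta_1,\dots,\delta_n)$ has no ratio $\delta_i/\delta_j$, $i\neq j$, of the form $u\mapsto u^m$ or $u\mapsto u^m|u|$ with $m\in\Z$. Suppose that $p$ splits completely in $F$, and let $X$ be a rigid space over $\Q_p$ carrying a family of $n$-dimensional representations of $\Gamma_F$.

\begin{defn}\label{d:intro}
Let $x\in X(\Q_p)$ be a smooth point, with a generic triangulation at each $v\mid p$. Let $T\subset T_xX$ be the space of tangent vectors along which all these triangulations deform. We say that $x$ is \emph{nondegenerate} if:
\begin{enumerate}
\item $T$ has codimension $[F:\Q]\,n(n-1)/2$, which is the largest possible;
\item the extensions between consecutive graded pieces are non-split;
\item for each $v$, the derivatives of the weights of $\delta_{v,1},\dots,\delta_{v,n}$ are distinct elements of $T^*$, and no three of them lie on an affine line.
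\end{enumerate}
\end{defn}

If $X$ is a deformation space then $T$ is a Selmer group, and (1) says that it is as small as it can be. Our main result is the following.

\begin{thm}\label{t:main}
Let $p$ be odd and completely split in $F$, and suppose that $X$ is irreducible. If $X$ has a nondegenerate point, then the points of $X(\Q_p)$ which are generic trianguline at all places above $p$ are Zariski dense in $X$.
\end{thm}

This follows from Theorem \ref{t:fern}. For $\mathrm{GL}_3$ over $\Q$ one has $r=1$, so the last part of (3) cannot hold; Theorem \ref{t:three} shows that it is then not needed. Nondegenerate points can be produced by allowing extra ramification, which gives:

\begin{thm}\label{t:lifts}
Let $F$ be any number field, $n\geq2$, and let $p\gg_{n,[F:\Q]}0$ split completely in $F$. Let $\br:\Gamma_{F,\cS}\to\gln(\F_p)$ be $\gln$-odd with image containing $\sln(\F_p)$. For each $v\mid p$ assume that $H^2(\Gamma_{F_v},\ad\br)=0$ and that $\br|_{\Gamma_{F_v}}$ has a generic trianguline lift to $\Z_p$. Then there is a finite set of primes $\cQ$ with the following property. Let $R$ be the universal ring for deformations with fixed determinant which are minimally ramified away from $\cQ$ and $p$, of Ramakrishna type at $\cQ$, and arbitrary above $p$. Then $R\cong\Z_p[[x_1,\dots,x_d]]$, and the $\Z_p$-points which are generic trianguline at all $v\mid p$ are Zariski dense in its rigid generic fibre.
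\end{thm}

This is Theorem \ref{t:global}. The local hypotheses hold for generic upper triangular and generic Fontaine--Laffaille representations (Remark \ref{r:examples}). It follows that crystalline points are dense as well, provided that torsion points are admitted: $R$ embeds in the product of its crystalline quotients (Corollary \ref{c:torsion}). In view of Hansen's conjecture \cite[Conjecture 1.2.3]{Han}, these results are the Galois counterpart of the density of the eigenvariety of $\gln/F$ in the spectrum of the $p$-adic Hecke algebra. The proofs use no automorphic forms.

We do not know how to remove the assumptions that $p$ splits completely and that the coefficients are $\Q_p$ (Remark \ref{r:limits}). The question raised in \cite{FKP}, whether $\br$ always has a geometric lift, is not settled here.

\subsection{}
Call a trianguline family a leaf. On a leaf we can no longer make all the weights integral, but we can make one difference of consecutive weights equal to a positive integer $k$. A rank two subquotient is then crystalline up to twist. It has a second triangulation, and a second leaf passes through the point. The difficulty is to repeat this indefinitely, since the position of the new leaf in weight space is governed by a Selmer group which we have no global means of controlling.

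We control it locally. The slope of the new leaf relative to the old one is an analytic function multiplied by the Euler factor
\[
\frac{(1-pq)(1-q/p)}{(1-q)^2},
\]
where $q$ is the ratio of the two Frobenius eigenvalues (Proposition \ref{p:angle}). This factor tends to $1$ as $k\to\infty$ but is never equal to $1$, so the new leaves cannot all satisfy an analytic degeneracy condition. Non-splitness is propagated by passing through points at which a neighbouring subquotient is Hodge--Tate but not de Rham. A single change of triangulation then suffices to enlarge a block of size $a$ to one of size $a+1$ (Lemma \ref{l:span}), and density follows by induction.

Comparing tangent spaces at a smooth point of the Zariski closure is the method of \cite{Col,Kis2,Ch1}, and the use of partial triangulations comes from \cite{Ch1}. The Euler factor is obtained by a rank one computation of the kind made in \cite{Ber,Nak}. Our auxiliary primes are those of Ramakrishna \cite{Ram}, chosen by the doubling method of \cite{KLR}. Formally smooth deformation rings for representations with large image were constructed earlier by Manoharmayum \cite{Man}.

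\section{Leaves and changes of triangulation}

\subsection{Recollections}\label{s:recall}

Throughout, $p$ is odd and rigid spaces are over $\Q_p$. A \emph{point} is a $\Q_p$-point, and polydiscs are closed. A smooth point has a basis of neighbourhoods which are polydiscs, and any non-empty open set of points of a polydisc is Zariski dense in it.

Let $\ro$ be the Robba ring over $\Q_p$ in the variable $\pi$, let $t=\log(1+\pi)$, and let $\gamma$ be a topological generator of $\Gamma=\Z_p^\times$. For an affinoid $Y$ and a continuous character $\delta:\Q_p^\times\to\mathcal O(Y)^\times$ we have the rank one $(\varphi,\Gamma)$-module $\ro_Y(\delta)=\ro_Ye_\delta$, whose weight is $w(\delta)=\log\delta(\gamma)/\log\gamma$. The weight of a $\Q_p$-valued character lies in $\Z_p$. Let $\theta$ be the character $u\mapsto u$ and $\chi=\theta|\theta|$ the cyclotomic character. The non-zero submodules of $\ro(\delta)$ are the $t^m\ro(\delta)=\ro(\theta^m\delta)$, $m\geq0$. We write $H^i(\delta)$ for $H^i(\ro(\delta))$, and call $\delta$ \emph{generic} if $\delta\notin\theta^{\Z}\cup\chi\theta^{\Z}$. This condition is open, because an affinoid of characters contains only finitely many non-generic ones. We use the following results.

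\begin{enumerate}
\item[(H1)] The cohomology of a $(\varphi,\Gamma)$-module $D$ over $Y$ is computed by a perfect complex compatible with base change, and it satisfies Tate duality and the Euler characteristic formula \cite[\S4]{KPX}. So the locus where $H^0(D_y)\neq0$ is Zariski closed, and the $H^1(D_y)$ form a vector bundle where $H^0$ and $H^2$ vanish. Moreover $\gamma-1$ is bijective on $D^{\psi=0}$ \cite[Theorem 3.1.1]{KPX}. The module $D$ has a Sen polynomial over $\mathcal O(Y)$, and if $D$ has rank one it is locally of the form $\ro_Y(\delta)$ \cite[\S6.2]{KPX}.
\item[(H2)] $H^1(\ro)$ is the two-dimensional tangent space of the space of characters, and $H^2(\ro)=0$. If $\delta$ is generic then $H^0(\delta)=H^2(\delta)=0$ and $\dim H^1(\delta)=1$. In that case the map $H^1(\delta)\to H^1(\theta^{-m}\delta)$ induced by $\ro\subset t^{-m}\ro$ is zero if $w(\delta)\in\{1,\dots,m\}$, and is bijective otherwise \cite[\S2]{Col}, \cite{Liu}.
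\item[(H3)] For de Rham $D$ there are functorial maps $\exp:\Ddr(D)\to H^1(D)$ and $\exp^*:H^1(D)\to\mathrm{Fil}^0\Ddr(D)$, which are adjoint under Tate duality up to a universal non-zero constant. The image of $\xi\in H^1(D)$ in $H^1(\Gamma,\Ddif(D))$ is $\exp^*(\xi)\cup\log$ \cite[\S\S2.3, 2.4]{Nak}.
\end{enumerate}

We trivialise $\Ddif(\ro(\eta))$ by the maps
\[
\iota_m(fe_\eta)=\eta(p)^{-m}f(\zeta_{p^m}e^{t/p^m}-1)e_\eta .
\]
If $\eta$ is generic and agrees with $\theta^{-j}$ on $\Z_p^\times$ for some $j\geq0$, we define $\nu:H^1(\eta)\to\Q_p$ by $\exp^*(s)=\nu(s)t^je_\eta$. This map is bijective. Indeed, by (H2) every class in $H^1(\chi\eta^{-1})$ dies on inverting $t$, so it is an exponential, and we apply (H3).

\subsection{Leaves}\label{s:leaves}

\begin{lem}\label{l:quot}
Let $D$ be a $(\varphi,\Gamma)$-module of rank $m$ over $Y$, let $y$ be a point, and let $D_y\to\ro(\delta)$ be a surjection with kernel $C$. Suppose that $H^0$ and $H^2$ of $C^\vee(\delta)$ vanish. Then near $y$ there is a closed subspace $Y'\ni y$, defined by $m-1$ equations, over which the surjection extends to $D|_{Y'}\to\ro_{Y'}(\tilde\delta)$. The differentials of the equations form the natural map
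\[
T_yY\to H^1(\End D_y)\to H^1(C^\vee(\delta)).
\]
At each of its points, the germ of $Y'$ is universal for extensions of the rank one quotient at that point.
\end{lem}

\begin{proof}
Let $V$ be a neighbourhood of $\delta$ in the space of characters, and consider $D^\vee(\delta^{\mathrm{univ}})$ over $Y\times V$. Its fibre at $(y,\delta)$ is an extension of $C^\vee(\delta)$ by $\ro$. So it has $\dim H^0=1$ and $H^2=0$, and there is an exact sequence
\[
0\to H^1(\ro)\to H^1(D_y^\vee(\delta))\to H^1(C^\vee(\delta))\to0 .
\]
By (H1), near $(y,\delta)$ the cohomology is computed by a complex $f:\mathcal O\to\mathcal O^{m+1}$ with $f(y,\delta)=0$. The derivative of $f$ along a tangent vector is the connecting map $H^0\to H^1$ of the corresponding first order deformation. On $T_\delta V$ it is the above inclusion of $H^1(\ro)$. Hence two components of $f$ define locally the graph of a map $Y\to V$, and the other $m-1$ define $Y'$ and have the stated differentials.

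Over $Y'$ the generator of $H^0$ is a map $D\to\ro_{Y'}(\tilde\delta)$ which is surjective at $y$. Using $\varphi$, surjectivity can be tested on a single closed annulus, so it holds over a neighbourhood of $y$. Conversely, a rank one quotient over a germ mapping to $Y$ gives a map from this germ to $Y\times V$, together with a unit annihilated by $f$. Thus $f$ vanishes on the germ, and the quotient is the pullback of the one just constructed.
\end{proof}

Now let $X$ be a polydisc, $\Sigma$ a finite set, and $D_v$, for $v\in\Sigma$, a $(\varphi,\Gamma)$-module of rank $n$ over $X$. A \emph{refinement} $\cF$ of a point $x$ consists of a triangulation
\[
0=D_{v,0}\subset\dots\subset D_{v,n},\qquad D_{v,i}/D_{v,i-1}=\ro(\delta_{v,i}),
\]
of each fibre $(D_v)_x$, such that $\delta_{v,i}/\delta_{v,j}$ is generic for all $i\neq j$. Put $w_{v,i}=w(\delta_{v,i})$ and $\Delta=\Sigma\times\{1,\dots,n-1\}$. For $\alpha=(v,i)\in\Delta$ put
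\[
\delta_\alpha=\delta_{v,i}/\delta_{v,i+1},\qquad w_\alpha=w(\delta_\alpha),\qquad B_\alpha=D_{v,i+1}/D_{v,i-1}.
\]
We call $B_\alpha$ a \emph{block}.

We only consider subsets $I\subset\Delta$ whose part $I_v$ over each $v$ is an interval, possibly empty. Let $\cF_I$ be obtained from $\cF$ by omitting the $D_{v,i}$ with $(v,i)\in I$, and put
\[
m_I=\sum_v\Bigl(\tbinom n2-\tbinom{|I_v|+1}{2}\Bigr).
\]
For $I\subset J$ one passes from $\cF_J$ to $\cF_I$ by splitting off rank one quotients and submodules one at a time. Lemma \ref{l:quot} and its dual therefore give a germ $L_I=L_I(x,\cF)\subset X$, universal for extensions of $\cF_I$, and $L_I$ is defined in $L_J$ by $m_I-m_J$ equations. Its tangent space $T_I=T_I(x,\cF)$ consists of the vectors along which $\cF_I$ deforms. We have $L_\Delta=X$. We write $L=L_\emptyset$ and $T=T_\emptyset$, and call $L$ the \emph{leaf} of $(x,\cF)$. The parameter, and so the weights, vary analytically on $L$.

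\begin{defn}
The pair $(x,\cF)$ is \emph{transverse} if $T$ has codimension $m_\emptyset$ in $T_xX$. It is \emph{nondegenerate} if it is transverse, all blocks are non-split, and for each $v$ the forms $dw_{v,1},\dots,dw_{v,n}$ on $T$ are distinct with no three on an affine line.
\end{defn}

If $(x,\cF)$ is transverse, every $L_I$ is smooth of codimension $m_I$. Both properties in the definition persist at the nearby points of $L$, with their induced refinements, which we also denote by $\cF$.

\subsection{Switching}\label{s:switch}

Let $B$ be a non-split extension of $\ro(\delta_2)$ by $\ro(\delta_1)$, with class $c\in H^1(\delta)$, where $\delta=\delta_1/\delta_2$. Assume that $\delta^{\pm1}$ are generic and that $\delta=\theta^k$ on $\Z_p^\times$ with $k\geq1$. By (H2), the extension splits over $t^k\ro(\delta_2)$ but not over $t^{k-1}\ro(\delta_2)$. So $B$ has a second triangulation, with parameter $(\theta^k\delta_2,\theta^{-k}\delta_1)$. It is again non-split, since otherwise $\ro(\delta_1)$ would not be saturated in $B$.

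For a first order deformation $\xi\in H^1(\End B)$, let $o(\xi)\in H^1(\delta^{-1})$ be its image, which is the obstruction to deforming the first triangulation. Let $\dot w(\xi)$ be the derivative of the difference of the Sen weights deforming $w(\delta_1)$ and $w(\delta_2)$.

\begin{lem}\label{l:two}
There is $\ell(c)\in\Q_p^\times$, with $c=\pm\exp(\ell(c)t^{-k}e_\delta)$ for a universal sign, such that the second triangulation deforms along $\xi$ if and only if
\[
\dot w(\xi)+\ell(c)\,\nu(o(\xi))=0 .
\]
\end{lem}

\begin{proof}
Twist so that $\delta_2=1$. Then $\Ddr(B)$ has a basis $e_1=t^{-k}e_\delta$, $e_2$, where $e_2$ lifts $1$ and belongs to the second rank one submodule. The line $\mathrm{Fil}^0$ is spanned by $e_2+\ell e_1$ for some $\ell\in\Q_p$. The definition of $\exp$ as a connecting map gives $c=\pm\exp(\ell e_1)$, so $\ell\neq0$.

Let $N=\exp^*(\xi)$ and write $Ne_j=N_{1j}e_1+N_{2j}e_2$. By functoriality $N_{21}=\nu(o(\xi))$. The obstruction for the second triangulation lies in $H^1(\theta^{-2k}\delta)$, on which $\nu$ is injective, so it vanishes exactly when $N_{12}=0$.

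The endomorphism $N$ preserves $\mathrm{Fil}^0$. Its eigenvalue on this line is $n_2=N_{22}+\ell N_{21}$, so its other eigenvalue is $n_1=N_{11}-\ell N_{21}$. On the deformation of $\Ddif(B)$, the Lie algebra of $\Gamma$ acts by $t\frac{d}{dt}+\epsilon N$. Modulo $t$, and in the basis $t^ke_1$, $e_2+\ell e_1$, this operator is $\diag(k+\epsilon n_1,\epsilon n_2)$. Thus $\dot w(\xi)=n_1-n_2$. Comparing coefficients of $e_1$ in $N(e_2+\ell e_1)=n_2(e_2+\ell e_1)$ now gives
\[
N_{12}=\ell(n_2-N_{11})=-\ell\,(\dot w(\xi)+\ell N_{21}).\qedhere
\]
\end{proof}

Let $(x,\cF)$ be transverse, and let $\alpha=(v,i)$ be such that $dw_\alpha\neq0$ on $T$. The leaf $L$ is a smooth hypersurface $z=0$ in $L_{\{\alpha\}}$, and $B_\alpha$ extends to a family over $L_{\{\alpha\}}$. By Lemma \ref{l:quot}, the obstruction map at $y\in L$ has the form
\begin{equation}\label{e:b}
o=dz\cdot b(y),
\end{equation}
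where $b$ is a nowhere vanishing section of the line bundle $H^1(\delta_\alpha^{-1})$ on $L$.

A point $y\in L$ is a \emph{switching point of weight $k$} (for $\alpha$) if $\delta_\alpha(y)=\theta^k$ on $\Z_p^\times$ with $k\geq1$. This means that $w_\alpha(y)=k$ and that $k$ lies in the class modulo $p-1$ given by $\delta_\alpha|_{\mu_{p-1}}$. Since $w_\alpha:L(\Q_p)\to\Z_p$ is open near $x$, \emph{the switching points of weight larger than any given bound are dense in $L(\Q_p)$ near $x$}.

Suppose also that $B_\alpha$ is non-split. At a switching point $y$, the second triangulation of $B_\alpha$ gives a new refinement $\cF'$. It satisfies $\cF'_{\{\alpha\}}=\cF_{\{\alpha\}}$, and its parameter has the same restriction to $\Z_p^\times$ as that of $\cF$. Near a point where $w_\alpha\neq0$, the functions $w_{v,i}$ and $w_{v,i+1}$ extend to $L_{\{\alpha\}}$ as the simple roots of the Sen polynomial of $B_\alpha$. So the weights on the old and new leaves are restrictions of the same functions on $L_{\{\alpha\}}$. Put $q=p^k/\delta_\alpha(p)$, evaluated at $y$, and
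\[
\cE(y)=\frac{(1-pq)(1-q/p)}{(1-q)^2}=1-\frac{(p-1)^2}{p}\cdot\frac{q}{(1-q)^2}.
\]
By genericity $\cE(y)$ is defined and non-zero. It is never $1$, and it tends to $1$ uniformly as $k\to\infty$.

\begin{prop}\label{p:angle}
Let $(x,\cF)$ be transverse, with $B_\alpha$ non-split and $dw_\alpha\neq0$ on $T$. Every neighbourhood of $x$ in $L$ contains a polydisc $U$, open in $L$, with a unit $g\in\mathcal O(U)^\times$ such that at each switching point $y\in U$
\[
T(y,\cF')=\ker\bigl(dw_\alpha+g(y)\cE(y)\,dz\bigr)\subset T_{\{\alpha\}}(y,\cF).
\]
In particular $(y,\cF')$ is transverse, and its leaf meets $L$ transversally in $L_{\{\alpha\}}$.
\end{prop}

\begin{proof}
Write $\delta=\delta_\alpha$, $w=w_\alpha$ and $a=\delta(p)$, and let $c$ be the class of $B_\alpha$, a nowhere vanishing section of $H^1(\delta)$ near $x$. By Lemma \ref{l:two} and \eqref{e:b} we must compute $\ell(c)\nu(b)$.

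Choose $n_0\geq1$ with $|p^{n_0}/a|<1$ and put
\[
h=(1+\pi)\varphi(\pi)^{n_0},\qquad f=\sum_{m\geq0}a^{-m}\varphi^m(h).
\]
The series converges on $|\pi|<1$. We have $f-a^{-1}\varphi(f)=h$ and $\psi(h)=0$, so $\psi(f)=a^{-1}f$. Let $\eta$ be $\delta^{-1}$ or $\chi\delta^{-1}$. Then $(1-\varphi)(fe_\eta)=he_\eta$ is killed by $\psi$. By (H1), $fe_\eta$ is the $\gamma$-component of a cocycle, and it defines an analytic section $s_\eta$ of $H^1(\eta)$.

We have $h(e^t-1)=e^t(e^{pt}-1)^{n_0}=\sum_jH(j)t^j/j!$, where
\[
H(j)=\sum_{l=0}^{n_0}(-1)^{n_0-l}\tbinom{n_0}{l}(1+pl)^j .
\]
This is an analytic function of $j\in\Z_p$, and $H(n_0)\neq0$. The coefficient of $t^j$ in $f(e^t-1)$ is $H(j)/\bigl(j!\,(1-p^j/a)\bigr)$. Next,
\[
\sum_{\zeta^p=1}f(\zeta e^{t/p}-1)=p\,(\psi f)(e^t-1)=pa^{-1}f(e^t-1),
\]
so the trace of $\iota_1(fe_\eta)$ from $\Q_p(\zeta_p)$ to $\Q_p$ is $\bigl(pf(e^t-1)-af(e^{t/p}-1)\bigr)e_\eta$. At a point where $\eta=\theta^{-j}$ on $\Z_p^\times$, $j\geq 0$, we take the coefficient of $t^j$ and find
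\[
\nu(s_\eta)=\frac{p}{(p-1)\log\gamma}\cdot\frac{1-ap^{-j-1}}{1-p^j/a}\cdot\frac{H(j)}{j!}.
\]
At a switching point of weight $k$ this applies to $s=s_{\delta^{-1}}$ with $j=k$, and to $s^*=s_{\chi\delta^{-1}}$ with $j=k-1$. In particular neither section is identically zero. Choose $U$ on which $c$, $s$, $s^*$ and $wH(w)H(w-1)$ have no zeros. At the switching points of $U$,
\[
\frac{\nu(s)}{\nu(s^*)}=\frac{H(k)}{kH(k-1)}\cdot\frac{(1-1/pq)(1-q/p)}{(1-q)(1-1/q)}=\frac{H(k)}{pkH(k-1)}\,\cE .
\]
By (H3), $\ell(c)\nu(s^*)=C\langle c,s^*\rangle$ for a constant $C\neq0$, and the Tate pairing $\langle c,s^*\rangle$ is a unit on $U$. Hence $\ell(c)\nu(b)=g\cE$ with
\[
g=C\,\langle c,s^*\rangle\cdot\frac bs\cdot\frac{H(w)}{p\,w\,H(w-1)}.\qedhere
\]
\end{proof}

\begin{cor}\label{c:indep}
One can choose $U$ so that the following holds at each of its switching points $y$. Every set of differences of weights whose differentials are linearly independent on $T(x,\cF)$ has the same property on $T(y,\cF)$ and on $T(y,\cF')$.
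\end{cor}

\begin{proof}
There are finitely many such sets, so we may treat one at a time, shrinking $U$ at each step. Take local coordinates $w_\alpha,y_2,\dots,y_r,z$ on $L_{\{\alpha\}}$. We may assume that some maximal minor $A_0$ of the matrix of derivatives of our differences along $\partial_{w_\alpha},\partial_{y_2},\dots,\partial_{y_r}$ is a unit on $U$. Replacing $\partial_{w_\alpha}$ by $\partial_{w_\alpha}-(g\cE)^{-1}\partial_z$ gives a basis of $T(y,\cF')$. The minor becomes $A_0+\cE^{-1}A_1$, with $A_1$ analytic on $U$.

If $A_0+A_1$ is identically zero, this equals $(1-\cE^{-1})A_0$, which is never zero. Otherwise shrink $U$ so that $A_0+A_1$ is a unit. The minor is then non-zero at all switching points of large weight, and we shrink $U$ again to avoid the finitely many remaining weights.
\end{proof}

\subsection{Switching preserves nondegeneracy}

Switching at $(v,i)$ changes the blocks at $(v,i-1)$ and $(v,i+1)$. By duality it is enough to study the first.

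\begin{lem}\label{l:three}
Let $M_1\subset M_2\subset M$ be a refinement of a module of rank three, with parameter $(\delta_1,\delta_2,\delta_3)$. Suppose that $M/M_1$ is non-split and that $\delta_2/\delta_3=\theta^k$ on $\Z_p^\times$, $k\geq1$. Let $M_1\subset M_2'\subset M$ be the switched refinement and put $\lambda=w(\delta_1/\delta_2)$. Then $M_2'$ is split if and only if $\Hom_{\varphi,\Gamma}(\ro(\theta^k\delta_3),M)\neq0$. Suppose that it is split.
\begin{enumerate}
\item If $\lambda\in\{1-k,\dots,0\}$, then $M_2$ is split.
\item If $\lambda\notin\{1-k,\dots,0\}$ and $M_2$ is split, then $M_1$ is a direct summand of $M$ as a $(\varphi,\Gamma)$-module.
\end{enumerate}
\end{lem}

\begin{proof}
By genericity, $\ro(\theta^k\delta_3)$ has no non-zero map to $M_1$, and its non-zero maps to $M/M_1$ are isomorphisms onto $M_2'/M_1$. This gives the first assertion. Now let $M_2'=M_1\oplus P$. Then $M/P$ is an extension of $\ro(\theta^{-k}\delta_2)$ by $M_1$, and the map $M_2\to M/P$ identifies $M_2$ with its pullback to $\ro(\delta_2)$. So the class of $M_2$ is the image of that of $M/P$ under
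\[
H^1(\theta^k\delta_1/\delta_2)\to H^1(\delta_1/\delta_2).
\]
By (H2) this map is zero in case (1) and bijective in case (2). In case (2) it follows that $M/P$ splits, which gives a retraction $M\to M_1$.
\end{proof}

\begin{prop}\label{p:nondeg}
Let $(x,\cF)$ be nondegenerate and $\alpha=(v,i)\in\Delta$. Every neighbourhood of $x$ in $L$ contains a switching point $y$, of weight $k$ say, such that $(y,\cF)$ and $(y,\cF')$ are nondegenerate and
\begin{equation}\label{e:avoid}
w_{v,i}(y)-w_{v,j}(y)\notin\{1,\dots,k\}\qquad\text{for all }j<i .
\end{equation}
\end{prop}

\begin{proof}
Take $U$ as in Corollary \ref{c:indep}, so close to $x$ that $\cF$ is nondegenerate throughout $U$. Shrinking it, we may assume that $w_\alpha$ is an affine function of one coordinate. The switching points of weight $k$ are then the points of a polydisc $U_k$. At each of them $(y,\cF')$ satisfies all the conditions for nondegeneracy, except that the blocks at $\beta=(v,i\pm1)$ might be split.

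For each such $\beta\in\Delta$ the map $(w_\alpha,w_\beta):U(\Q_p)\to\Z_p^2$ is a submersion. Fix $y_0\in U$. For large $N$ the image contains $(w_\alpha(y_0),w_\beta(y_0))+p^N\Z_p^2$. Choose $k>p^N$ congruent to $w_\alpha(y_0)$ modulo $p^N$ and in the required class modulo $p-1$. Then for each $\beta$ there is a point of $U_k$ at which $w_\beta\in\{1-k,\dots,0\}$. By Lemma \ref{l:three}(1) or its dual, the new block at $\beta$ is non-split at that point. By the first assertion of the lemma and (H1), it is non-split on a dense Zariski open subset of $U_k$.

For $j<i$ the function $w_{v,i}-w_{v,j}$ is not constant on $U_k$, because $dw_{v,j}$, $dw_{v,i}$, $dw_{v,i+1}$ are not collinear. So \eqref{e:avoid} also holds on a dense Zariski open subset of $U_k$. Take $y$ in the intersection of these subsets.
\end{proof}

\begin{lem}\label{l:span}
Let $\alpha=(v,a)$, let $I_v=\{1,\dots,a-1\}$ and put $J=I\cup\{\alpha\}$. Let $(y,\cF)$ be transverse, with $B_\alpha$ non-split and $dw_\alpha\neq0$ on $T$. If $y$ is a switching point for $\alpha$ and \eqref{e:avoid} holds with $i=a$, then
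\[
T_I(y,\cF)+T_I(y,\cF')=T_J(y,\cF).
\]
\end{lem}

\begin{proof}
We omit $v$ from the notation. Both summands have codimension at most $a$ in $T_J$, so it suffices to show that their intersection has codimension at least $2a$. Put $I^-=I\setminus\{(v,a-1)\}$. Then $T_{I^-}(y,\cF)$ has codimension $2a-1$ in $T_J$. The form $dw_\alpha$ is defined on it, and is non-zero because it is non-zero on $T$. We show that the intersection lies in its kernel.

Let $\xi$ belong to the intersection. Along $\xi$ we have deformations $\tilde D_a\subset\tilde D_{a+1}$ and $\tilde D_{a+1}\to\tilde P$, where $P=D_{a+1}/D_a'=t^{-k}\ro(\delta_a)$. Their composite deforms the map $\mathrm{pr}:D_a\to\ro(\delta_a)\subset P$. So the classes of $\tilde D_a$ and $\tilde P$ have the same image in $H^1(D_a^\vee\otimes P)$. The image of the second class vanishes on restriction to $D_{a-1}=\ker(\mathrm{pr})$. Hence the obstruction to deforming $D_{a-1}$ inside $\tilde D_a$ is killed by
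\[
H^1(D_{a-1}^\vee(\delta_a))\to H^1(t^{-k}D_{a-1}^\vee(\delta_a)).
\]
By \eqref{e:avoid}, (H2) and d\'evissage, this map is bijective. So $D_{a-1}$ deforms, that is, $\xi\in T_{I^-}(y,\cF)$. Its deformation maps to zero in $\tilde P$, since there is no non-zero map $D_{a-1}\to P$. Thus $B_\alpha$ deforms along $\xi$ together with both of its triangulations, and Lemma \ref{l:two} gives $dw_\alpha(\xi)=0$.
\end{proof}

\section{Density theorems}

\subsection{The general density theorem}

We keep the notation of \S\ref{s:leaves}.

\begin{thm}\label{t:fern}
If some point of the polydisc $X$ has a nondegenerate refinement, then the points which have one are Zariski dense in $X$.
\end{thm}

\begin{proof}
Go from $\emptyset$ to $\Delta$ by adjoining $(v,1),\dots,(v,n-1)$ in this order, for one $v$ after another. For the sets $I$ in this chain we prove the following by induction.

\smallskip
$(*_I)$ \emph{Let $(x,\cF)$ be nondegenerate and let $Y$ be a small polydisc around $x$ in $L_I(x,\cF)$. Let $\mathcal N$ be the set of nondegenerate pairs $(y,\mathcal G)$ such that $y\in Y$ and $\mathcal G_I$ is the fibre at $y$ of the extension of $\cF_I$. Then the points underlying $\mathcal N$ are Zariski dense in $Y$.}
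\smallskip

For $I=\emptyset$ this holds because nondegeneracy is open on a leaf, and $(*_\Delta)$ is the theorem. Assume $(*_I)$ and let $J=I\cup\{\alpha\}$ be the next set. Let $Y$ and $\mathcal N$ be as in $(*_J)$, and let $Z\subset Y$ be the reduced Zariski closure of the points underlying $\mathcal N$. By $(*_I)$, the germ $L_I(y,\mathcal G)$ is contained in $Z$ for every $(y,\mathcal G)\in\mathcal N$.

The smooth locus of $Z$ is Zariski open and dense, so it contains $y$ for some $(y,\mathcal G)\in\mathcal N$. It then contains the nearby points of the leaf. By Proposition \ref{p:nondeg} we may assume that $y$ is a switching point for $\alpha$, that it satisfies \eqref{e:avoid}, and that $(y,\mathcal G')$ is nondegenerate. As $\mathcal G'_J=\mathcal G_J$, this pair also lies in $\mathcal N$. Lemma \ref{l:span} gives
\[
T_yZ\supset T_I(y,\mathcal G)+T_I(y,\mathcal G')=T_yY .
\]
Since $Z$ is smooth at $y$, it has the dimension of $Y$ there, and so $Z=Y$.
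\end{proof}

To deduce Theorem \ref{t:main}, apply this to a polydisc around the given point. Here $\Sigma$ is the set of places above $p$, and $D_v$ is the family of $(\varphi,\Gamma)$-modules attached by \cite{BC} to the restriction to $\Gamma_{F_v}=\Gamma_{\Q_p}$.

\subsection{One-dimensional leaves in rank three}

The results of this subsection are needed only for $\mathrm{GL}_3$ over $\Q$. We use the following observation. Let $L$ be the hyperplane $z=0$ in a polydisc $Y$.

\smallskip
$(\dagger)$ \emph{If $f\in\mathcal O(Y)$ vanishes on a collection of smooth hypersurface germs which meet $L$ transversally at a Zariski dense set of points of $L$, then $f=0$.}
\smallskip

Indeed, such an $f$ is divisible by $z$, and $f/z$ has the same property.

\begin{lem}\label{l:ribet}
Let $(x,\cF)$ be transverse, with $dw_\alpha\neq0$ on $T$. Whether or not $B_\alpha$ is split, the points which have a refinement are Zariski dense in every small polydisc $Y$ around $x$ in $L_{\{\alpha\}}$.
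\end{lem}

\begin{proof}
We change the lattice along $L$, as in Ribet's lemma. Let $\alpha=(v,i)$ and let $B^\sharp$ be the kernel of $B_\alpha\to B_\alpha|_L\to\ro_L(\delta_{v,i+1})$. Since $\ro_L=\ro_Y/z$, it is finite projective, and it is a $(\varphi,\Gamma)$-module over $Y$ equal to $B_\alpha$ away from $L$. Its restriction to $L$ is an extension of $\ro_L(\delta_{v,i})$ by $z\ro_L(\delta_{v,i+1})$. Passing from an adapted basis $e_1,e_2$ of $B_\alpha$ to $e_1,ze_2$ divides the lower left matrix entries by $z$. So the class of this extension is the section $b$ of \eqref{e:b}, and the extension is nowhere split.

The points $y\in L$ at which $\delta_\alpha^{-1}=\theta^k$ on $\Z_p^\times$ for some $k\geq1$ are dense. At each of them $B^\sharp_y$ has a second triangulation. By Lemma \ref{l:two}, it deforms along $\xi\in T_yL$ only if $dw_\alpha(\xi)=0$. By Lemma \ref{l:quot} it therefore extends over a smooth hypersurface germ transverse to $L$. The points of this germ outside $L$ have refinements, and we conclude by $(\dagger)$.
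\end{proof}

Now let $|\Sigma|=1$, $n=3$ and $\dim X=4$, so that transverse leaves are curves. Call $(x,\cF)$ \emph{active} if it is transverse and $dw_1,dw_2,dw_3$ are distinct on $T$. Call it \emph{weakly nondegenerate} if, in addition, $B_1$ and $B_2$ are non-split. Put $\lambda=w_1-w_2$ and $\kappa=w_2-w_3$, and let $\sigma=d\lambda/d\kappa$ be the slope of an active leaf. Let
\[
\Lambda=\tfrac1{p-1}\Z[1/p]\cap[-1,0]\subset\Q_p .
\]
Every bounded subset of $\Q_p$ meets $\Lambda$ in a finite set. Switching points below are for $\alpha=2$.

\begin{lem}\label{l:slope}
Let $U$ be a disc in an active leaf, with coordinate $\kappa$. Suppose that $\lambda\in\{-k,\dots,0\}$ at every switching point of $U$, where $k$ is its weight. Then $\sigma\in\Lambda$ at every point of $U$.
\end{lem}

\begin{proof}
Consider the difference quotients of $\lambda$ between the switching points of weights $k$ and $k+(p-1)p^m$, as $m\to\infty$. They lie in $\frac1{p-1}\Z[1/p]$ and in a real interval $[-1-o(1),o(1)]$, and they converge $p$-adically to $\sigma(k)$. So they take finitely many values, and $\sigma(k)\in\Lambda$. Finally, switching points are dense and $\Lambda$ is closed.
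\end{proof}

\begin{thm}\label{t:three}
Let $|\Sigma|=1$, $n=3$ and $\dim X=4$. If some point has a weakly nondegenerate refinement, then the points which have a refinement are Zariski dense in $X$.
\end{thm}

\begin{proof}
Let $W$ be the set of points with a weakly nondegenerate refinement, and let $(x,\cF)$ be weakly nondegenerate.

\emph{Step 1. If $f\in\mathcal O(X)$ vanishes at all points which have a refinement, then $df(x)=0$.} We have $\sigma(x)\neq0,-1$, so $\sigma(x)$ and $\sigma(x)^{-1}$ are not both in $\Lambda$. Dualising if necessary, assume that $\sigma(x)\notin\Lambda$. By Corollary \ref{c:indep} and Lemma \ref{l:slope}, there are switching points $y$ arbitrarily close to $x$ at which $\cF$ and $\cF'$ are active and $\lambda(y)\notin\{-k,\dots,0\}$. By Lemma \ref{l:ribet}, $f$ vanishes on $L_{\{1\}}(y,\cF)$ and on $L_{\{1\}}(y,\cF')$. By Lemma \ref{l:span}, $df(y)=0$. Now let $y$ tend to $x$.

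\emph{Step 2. The Zariski closure of $W$ contains $L_{\{2\}}(x,\cF)$.} We may move $x$ slightly along $L$ and work in an arbitrarily small polydisc $Y\subset L_{\{2\}}$ around it. So we may assume that $Y$ has coordinates $\kappa,z$, that $L\cap Y=\{z=0\}$ is a disc as in Corollary \ref{c:indep} on which $\cF$ is weakly nondegenerate, and that $D_1$ is a direct summand of $D$ at no point of $Y$. Suppose that a non-zero $h\in\mathcal O(Y)$ vanishes on $W\cap Y$.

Let $\mathcal A$ be the set of active pairs $(y,\mathcal G)$ with $y\in Y$ and $h(y)\neq0$ such that $\mathcal G$ has first step $D_1$, has non-split second block, has weights $w_1(y),w_2(y),w_3(y)$ in this order, and has the same parameter on $\mu_{p-1}$ as $\cF$. Applying $(\dagger)$ to the leaves obtained by switching along $L$ shows that the points underlying $\mathcal A$ are Zariski dense in $Y$. Since they are not in $W$, every pair in $\mathcal A$ has split first block.

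Take a pair in $\mathcal A$, and a disc $U$ in its leaf, arbitrarily close to it, as in Corollary \ref{c:indep}. At each switching point of $U$ both refinements are in $\mathcal A$. So Lemma \ref{l:three}(2) gives
\begin{equation}\label{e:range}
\lambda\in\{1-k,\dots,0\}\quad\text{at the switching point of weight $k$ in $U$.}
\end{equation}
By Lemma \ref{l:slope} and continuity, every pair in $\mathcal A$ has slope in $\Lambda$.

By Proposition \ref{p:angle}, the new leaf at a switching point of $U$ has slope $\sigma+\cE^{-1}\tau$. Here $\tau$ is analytic on $U$, and it vanishes exactly where the $2$-form $d\lambda\wedge d\kappa$ on $Y$ does. These slopes lie in a finite subset of $\Lambda$. Switching points of large weight are dense and $\cE\to1$, so $\sigma+\tau$ takes values in the same finite set. Hence $\cE^{-1}\tau=\tau$ at switching points of large weight. As $\cE\neq1$, we get $\tau=0$.

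It follows that $d\lambda\wedge d\kappa$ vanishes at all points underlying $\mathcal A$, and so on $Y$. Thus $\lambda$ is a function of $\kappa$ alone. By \eqref{e:range}, we have $\lambda\in\{1-k,\dots,0\}$ at infinitely many switching points of the original leaf $L$. By Lemma \ref{l:three}(1), the new refinements at these points are weakly nondegenerate, so $h$ vanishes on their leaves. This contradicts $(\dagger)$.

\emph{Step 3.} By duality, the closure $Z$ of $W$ also contains $L_{\{1\}}(x,\cF)$. Choose $x\in W$ in the smooth locus of $Z$. The planes $T_{\{1\}}$ and $T_{\{2\}}$ meet in the line $T$, so $\dim Z\geq3$. If the theorem were false, some non-zero squarefree element $f$ of the factorial ring $\mathcal O(X)$ would vanish at all points which have a refinement. By Step 1, $Z$ would lie in the singular locus of the reduced hypersurface $f=0$, which has dimension at most $2$.
\end{proof}

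\subsection{Auxiliary primes}\label{s:aux}

From now on $p\gg_n0$ splits completely in $F$, and $\br:\Gamma_{F,\cS}\to\gln(\F_p)$ has image containing $\sln(\F_p)$ and satisfies $H^2(\Gamma_{F_v},\ad\br)=0$ for $v\mid p$. All lifts have determinant $\mu$, the Teichm\"uller lift of $\det\br$. Let $\fg=\ad^0\br$. Its Tate dual is $\fg(1)$, and these two modules are absolutely irreducible and not isomorphic. Put
\[
d=[F:\Q](n^2-1)-\sum_{v\mid\infty}\dim\fg^{\Gamma_{F_v}},\qquad r=d-[F:\Q]\tbinom n2 .
\]
If $\br$ is $\gln$-odd, these are the numbers in \eqref{e:dims}.

Let $\rho_m$ be a lift to $\Z/p^m$. An element $\sigma\in\Gamma_F$ is \emph{good} for $\rho_m$ if, in some basis, $\rho_m(\sigma)=\diag(u_1,\dots,u_n)$ with $u_1=\chi(\sigma)u_2$, where modulo $p$ the $u_i$ are distinct and no other ratio $u_i/u_j$ equals $\chi(\sigma)$. A prime $\fq\notin\cS$ is good for $\rho_m$ if $\rho_m$ is unramified at $\fq$ and a Frobenius element $\sigma_\fq$ is good. For such a prime, $H^1(\Gamma_{F_\fq},\fg)$ is the sum of the unramified classes, which come from the diagonal matrices, and one ramified line, which comes from the $(1,2)$ entry. For $\phi\in H^1(\Gamma_{F_\fq},\fg)$ and unramified $\psi\in H^1(\Gamma_{F_\fq},\fg(1))$ put
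\[
a_\fq(\phi)=\phi(\sigma_\fq)_{11}-\phi(\sigma_\fq)_{22},\qquad b_\fq(\psi)=\psi(\sigma_\fq)_{21}.
\]
Then $b_\fq$ is the Tate pairing with a generator of the ramified line.

A local lift at $\fq$ is \emph{of Ramakrishna type} if, up to equivalence, $\sigma_\fq$ is diagonal with $u_1=\chi(\sigma_\fq)u_2$ and inertia acts through the $(1,2)$ root group. This is a formally smooth condition, with tangent space $\ker a_\fq$ of dimension $\dim\fg^{\Gamma_{F_\fq}}$; see \cite{Ram} and \cite[\S4.2]{Pat}. At the finite places $v\nmid p$ of $\cS$ we impose the minimally ramified condition of \cite[\S2.4.4]{CHT}. It is canonical, hence defined over $\Z_p$, and it is also formally smooth with tangent space of dimension $\dim\fg^{\Gamma_{F_v}}$. We impose nothing above $p$.

For a finite set $\cQ$ of primes good for $\br$, let $R_\cQ$ be the universal ring for deformations to $\Gamma_{F,\cS\cup\cQ}$ with these conditions. Let $\Sel_\cQ$ be its tangent space and $\Sel_\cQ^\perp$ the dual Selmer group. The Greenberg--Wiles formula gives
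\begin{equation}\label{e:GW}
\dim\Sel_\cQ=d+\dim\Sel^\perp_\cQ,
\end{equation}
and $R_\cQ\cong\Z_p[[x_1,\dots,x_d]]$ if $\Sel_\cQ^\perp=0$.

\begin{lem}\label{l:cheb}
Let $\phi_1,\dots,\phi_s\in H^1(\Gamma_F,\fg)$ and $\psi_1,\dots,\psi_{s'}\in H^1(\Gamma_F,\fg(1))$ be linearly independent families. There are infinitely many primes $\fq$, good for $\rho_m$, at which these classes are unramified and the $a_\fq(\phi_i)$ and $b_\fq(\psi_j)$ take any prescribed values.
\end{lem}

\begin{proof}
Let $K=F(\rho_m,\zeta_{p^m})$. No proper subgroup of $\sln(\Z/p^m)$ surjects onto $\sln(\F_p)$, so $\sln(\Z/p^m)$ is the commutator subgroup of $\mathrm{Gal}(K/F)$. Choose $g\in\Gamma_F$ with $\chi(g)\equiv2\pmod p$, and put $(e_1,\dots,e_n)=(1,0,3,5,\dots)$ and $e=\sum e_i$. Multiplying $g^n$ by a product of commutators, we get $\sigma_0$ with $\chi(\sigma_0)=\chi(g)^n$ and
\[
\rho_m(\sigma_0)=\mu(g)\diag(\chi(g)^{ne_i-e}).
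\]
For $p\gg_n0$ this element is good.

We have $H^1(\sln(\F_p),\fg)=0$ by \cite{CPS}. The congruence kernel of $\sln(\Z/p^m)$, for $m\geq 2$, has Frattini quotient $\fg$, and $\sln(\Z/p^2)\to\sln(\F_p)$ does not split. So inflation--restriction gives $H^1(\sln(\Z/p^m),\fg)=0$. Hence $H^1(\mathrm{Gal}(K/F),-)$ vanishes on $\fg$ and $\fg(1)$, and our classes remain independent on $\Gamma_K$. By Schur's lemma they define a surjection $\Gamma_K\to\fg^s\oplus\fg(1)^{s'}$. The cocycles therefore take arbitrary simultaneous values on the coset $\Gamma_K\sigma_0$, and we apply Chebotarev's theorem.
\end{proof}

The next lemma is a form of the doubling method of \cite{KLR}. We arrange it as a pigeonhole argument, as in the proof of \cite[Theorem 13]{SW}.

\begin{lem}\label{l:double}
Let $\rho_m$ be unramified outside a finite set $\cT\supset\cS$. Let $\phi_1,\dots,\phi_s\in H^1(\Gamma_{F,\cT},\fg)$ be independent, and let $\xi\in\bigoplus_{v\in\cT}H^1(\Gamma_{F_v},\fg)$. There are two primes $\fq,\fq'\notin\cT$, good for $\rho_m$, and a class $h\in H^1(\Gamma_{F,\cT\cup\{\fq,\fq'\}},\fg)$ with $h|_\cT=\xi$, such that $a_\fq$ and $a_{\fq'}$ vanish on $h,\phi_1,\dots,\phi_s$.
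\end{lem}

\begin{proof}
We construct good primes $\fq_1,\fq_2,\dots$ and classes $h_1,h_2,\dots$ as follows. Outside $\cT$, the class $h_j$ is to be ramified exactly at $\fq_j$. Writing $c_i=a_{\fq_i}(h_i)$, we require
\[
h_j|_\cT=\xi/2,\qquad a_{\fq_j}(\phi_l)=0,\qquad a_{\fq_i}(h_j)=a_{\fq_j}(h_i)=-c_i\quad(i<j).
\]
At the $j$th step let $\cT'=\cT\cup\{\fq_1,\dots,\fq_{j-1}\}$. Extend $\xi/2$ to a collection $\xi'$ on $\cT'$ by unramified classes with $a_{\fq_i}=-c_i$. The classes $\phi_l,h_1,\dots,h_{j-1}$ are independent, in view of their ramification. By Lemma \ref{l:cheb} we can choose $\fq_j$ so that $a_{\fq_j}$ has the required values on them, and so that $b_{\fq_j}(\psi)=-\langle\xi',\psi\rangle$ for all $\psi\in H^1(\Gamma_{F,\cT'},\fg(1))$. The Poitou--Tate sequence then gives a class $h_j$, ramified at $\fq_j$, which restricts to $\xi'$ on $\cT'$ and is unramified elsewhere.

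After $p+1$ steps we have $c_i=c_j$ for some $i<j$. Take $\fq=\fq_i$, $\fq'=\fq_j$ and $h=h_i+h_j$.
\end{proof}

\begin{prop}\label{p:jet}
Let $N\geq1$. For $v\mid p$ let $\rho_v$ be a lift of $\br|_{\Gamma_{F_v}}$ to $\Z_p$, and let $\xi_1,\dots,\xi_d\in\bigoplus_{v\mid p}H^1(\Gamma_{F_v},\fg)$ be independent. There is a set $\cQ$ such that:
\begin{enumerate}
\item $R_\cQ\cong\Z_p[[x_1,\dots,x_d]]$;
\item some $\Z_p$-point of $R_\cQ$ is equivalent to $\rho_v$ modulo $p^N$ at every $v\mid p$;
\item $\Sel_\cQ$ has a basis which restricts to $\xi_1,\dots,\xi_d$.
\end{enumerate}
\end{prop}

\begin{proof}
We enlarge $\cQ$ repeatedly and write $\cT=\cS\cup\cQ$. Using Lemma \ref{l:cheb}, first arrange that no non-zero class in $H^1(\Gamma_{F,\cT},\fg(1))$ is trivial at all places of $\cT$. By duality, $H^2(\Gamma_{F,\cT},\fg)$ then injects into the sum of the local groups. This remains true when $\cT$ grows.

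Suppose that $\rho_m$ is a $\Z/p^m$-point of $R_\cQ$, equivalent to $\rho_v$ modulo $p^m$ at each $v\mid p$. At each place of $\cT$ it has a local lift of the required kind. So it has a global lift $\rho'_{m+1}$, which differs from these local lifts by a collection of classes $\xi$. Apply Lemma \ref{l:double} to $\rho'_{m+1}$ and $\xi$, and adjoin $\fq,\fq'$ to $\cQ$. Then $\rho_{m+1}=(1+p^mh)\rho'_{m+1}$ satisfies all the conditions, including those at the new primes. In this way we reach $\rho_N$.

All further primes are chosen good for $\rho_N$, so that $\rho_N$ remains a point of $R_\cQ$. Apply Lemma \ref{l:double} $d$ more times, the $i$th time with $\xi$ equal to $\xi_i$ above $p$ and zero elsewhere. We obtain $\phi_1,\dots,\phi_d\in\Sel_\cQ$ restricting to the $\xi_i$.

Suppose that $\Sel_\cQ^\perp$ contains some $\psi\neq0$. By \eqref{e:GW} there is $\phi\in\Sel_\cQ$ independent of the $\phi_i$. Choose $\fq$ with $b_\fq(\psi)\neq0$, $a_\fq(\phi)\neq0$ and all $a_\fq(\phi_i)=0$. Global reciprocity against $\psi$ shows that every class in $\Sel_{\cQ\cup\{\fq\}}$ is unramified at $\fq$. So this group is the kernel of $a_\fq$ on $\Sel_\cQ$. It is smaller than $\Sel_\cQ$ and still contains the $\phi_i$. We repeat this until the dual Selmer group vanishes. Then $R_\cQ$ is formally smooth, and $\rho_N$ lifts to $\Z_p$.
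\end{proof}

\subsection{Density of trianguline lifts of odd representations}

We can now prove Theorem \ref{t:lifts}, in a form which also allows some signatures that are not odd.

\begin{thm}\label{t:global}
Let $\br$ be as in \S\ref{s:aux}, with $p\gg_{n,[F:\Q]}0$. Assume that $\br$ is $\gln$-odd or that $r\geq2$. Assume that $\br|_{\Gamma_{F_v}}$ has a generic trianguline lift $\rho_v$ to $\Z_p$ for each $v\mid p$. Then there is a set $\cQ$ such that $R_\cQ\cong\Z_p[[x_1,\dots,x_d]]$ and the $\Z_p$-points which are generic trianguline at all $v\mid p$ are Zariski dense in its rigid generic fibre.
\end{thm}

\begin{proof}
By \eqref{e:dims}, either $r\geq2$, or $r=1$ and $n=2$, or $r=1$, $n=3$ and $F=\Q$. In the last case $d=4$, and we read ``weakly nondegenerate'' for ``nondegenerate'' below. By Theorems \ref{t:fern} and \ref{t:three}, it suffices to find $\cQ$ such that $R_\cQ$ is formally smooth of relative dimension $d$ and has a nondegenerate point.

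\emph{The local leaf.} Since $p\nmid n$, we may twist $\rho_v$ so that its determinant is $\mu$. The completed tensor product of the framed lifting rings at $v\mid p$ is a power series ring $R^{\mathrm{loc}}=\Z_p[[y_1,\dots,y_h]]$. Consider the refined point of its generic fibre given by the $\rho_v$. The tangent space there surjects onto $\bigoplus_vH^1(\End^0D_v)$.

Let $\mathfrak b_v\subset\End^0D_v$ be the stabiliser of the triangulation. By (H2), $H^2$ vanishes on all graded pieces of $\End^0D_v$, and $H^0$ vanishes on the off-diagonal ones. Hence the image of $H^1(\mathfrak b_v)$ in $H^1(\End^0D_v)$ has codimension $\binom n2$, and the point is transverse. For the same reason, $H^1(\mathfrak b_v)$ surjects onto $H^1$ of the quotient of $\mathfrak b_v$ formed by the diagonal and the first superdiagonal. So on the local leaf the only linear relations among the $dw_{v,i}$ are $\sum_idw_{v,i}=0$, and no block is split along the whole leaf. After moving along the leaf we may assume that all blocks are non-split. We take this point as the origin $y=0$.

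\emph{Choice of a tangent space.} Let $f_1,\dots,f_{d-r}$ be equations for the local leaf near $0$, and extend the weights to analytic functions near $0$. Suppose that a family is pulled back from $R^{\mathrm{loc}}$, and that a smooth point $x$ of its base maps to a point of the local leaf near $0$. Then $x$ is nondegenerate as soon as each of finitely many lists of functions has linearly independent differentials at $x$. One list is $f_1,\dots,f_{d-r}$. The others are obtained by adding to it one difference of weights or, if $r\geq2$, two differences $w_{v,i}-w_{v,j}$ and $w_{v,j}-w_{v,l}$ with $i<j<l$.

Each list has at most $d$ members, and their differentials at $y=0$ are independent. Transform each list by a constant invertible matrix, so that its differentials at $0$ form part of a basis of $\bigoplus\Z_p\,dy_i$. The reduction of this lattice is dual to $Z^1=\bigoplus_{v\mid p}Z^1(\Gamma_{F_v},\fg)$. Choose a linear map $\bar\jmath:\F_p^d\to Z^1$ such that the reduced differentials of each list remain independent after pullback, and such that the composite to $\bigoplus_{v\mid p}H^1(\Gamma_{F_v},\fg)$ is injective. The latter space has dimension at least $d$. So these conditions are implied by the non-vanishing of one non-zero polynomial, whose degree is bounded in terms of $n$ and $[F:\Q]$. They can therefore be met when $p$ is large.

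\emph{Intersection with the leaf.} For large $N$, apply Proposition \ref{p:jet} with $N+1$ in place of $N$, and with the classes given by $\bar\jmath$. Choose coordinates on $R_\cQ$ centred at the point in (2) and dual to the basis in (3). The ring $R_\cQ$ surjects onto
\[
\Z/p^{N+1}\times_{\F_p}\F_p[x_1,\dots,x_d]/(x_1,\dots,x_d)^2 .
\]
Over this quotient the universal deformation is, at each $v\mid p$, equivalent to the lift prescribed by $\rho_v$ and $\bar\jmath$. Lifting the conjugating matrices to $R_\cQ$, we obtain a map $R^{\mathrm{loc}}\to R_\cQ$. It is given by integral power series $y=\jmath(x)$ with
\[
\jmath(0)\equiv0\pmod{p^{N+1}},\qquad d\jmath_0\equiv\bar\jmath\pmod p .
\]

Let $N$ be large in terms of the lists alone. Then the series $p^{-N}f_i(\jmath(p^Nx))$ converge on the unit polydisc and have integral coefficients. Modulo $p$ they are the independent linear forms $df_i\circ\bar\jmath$. By Hensel's lemma there is $x\in p^N\Z_p^d$ such that $\jmath(x)$ lies on the local leaf. We have $\jmath(x)\in p^N\Z_p^h$. So the blocks at $x$ are non-split, and the differentials of each list at $\jmath(x)$ are congruent modulo $p$ to those at $0$. Since $d\jmath_x\equiv\bar\jmath$, their pullbacks are independent. Thus $x$ is nondegenerate.
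\end{proof}

For a collection $\mathbf h=(\mathbf h_v)_{v\mid p}$ of sets of $n$ distinct integers, let $R_\cQ^{\mathbf h}$ be the largest quotient of $R_\cQ$ over which, for each $v\mid p$, the local lift factors through Kisin's crystalline lifting ring of weights $\mathbf h_v$ \cite{Kis1}. We do not remove the $p$-torsion from $R_\cQ^{\mathbf h}$.

\begin{cor}\label{c:torsion}
For $\cQ$ as in Theorem \ref{t:global}, the map $R_\cQ\to\prod_{\mathbf h}R_\cQ^{\mathbf h}$ is injective.
\end{cor}

\begin{proof}
Let $x$ be a generic trianguline $\Z_p$-point and let $v\mid p$. By the description of the local leaf above, and by twisting, we can vary the $n$ weights at $v$ freely in a local trianguline family. So the local representation at $x$ is a limit of generic trianguline lifts with $\delta_i=\theta^{k_i}$ on $\Z_p^\times$, for integers $k_1>\dots>k_n$. By (H2) their triangulations split after inverting $t$, so they are crystalline. Hence for each $m$ the reduction of $x$ modulo $p^m$ factors through some $R_\cQ^{\mathbf h}$. An element of the kernel thus vanishes at every such $x$, and it is zero by the theorem.
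\end{proof}

\begin{rem}\label{r:examples}
The two local hypotheses at $v\mid p$ hold in the following cases.
\begin{enumerate}
\item $\br|_{\Gamma_{F_v}}$ is upper triangular, and no ratio of its diagonal characters is the mod $p$ cyclotomic character. All the relevant groups $H^2$ then vanish, so any generic lifts of the diagonal characters extend to an upper triangular lift.
\item Up to twist, $\br|_{\Gamma_{F_v}}$ is Fontaine--Laffaille with weights $0\leq h_1<\dots<h_n\leq p-3$ and $h_{i+1}-h_i\geq2n+2$; it may be irreducible. Its weights are disjoint from those of its cyclotomic twist, so $H^2(\Gamma_{F_v},\ad\br)=0$. Its crystalline lifts have Frobenius matrix $g\cdot\diag(p^{h_i})$, where $g\in\gln(\Z_p)$ is any matrix with a prescribed reduction. Replacing $g$ by $g+ps$ for a suitable $s\in\Z_p$, we may assume that its leading principal minors have valuation at most $n$. The Newton polygon then has $n$ slopes which differ by at least $2$. So the Frobenius eigenvalues lie in $\Q_p$, and the lift is generic trianguline.
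\end{enumerate}
\end{rem}

\begin{rem}\label{r:limits}
The essential use of the assumptions that $F_v=\Q_p$ and that the coefficients are $\Q_p$ is to make the weights take values in $\Z_p$, where the positive integers are dense. This is why every leaf, however small, has switching points. To treat larger coefficient fields by this method one would need a lower bound for the size of the new leaves.
\end{rem}

\end{document}
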